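# Derived equivalences preserving the universal object on moduli spaces of sheaves on K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a smooth projective moduli space of stable objects on a K3 surface $S$, of dimension $2n\ge 4$ and with Mukai vector $v$. We show that the functor $D^b(S)\to D^b(M,\alpha)$ induced by the universal object is independent of the stability condition, up to an equivalence of its target. This proves a conjecture of Addington, Donovan and Meachan. For fine moduli spaces, and for all moduli spaces when $S$ has Picard rank at least 2, we classify these functors: the only invariant is $\pm v$ modulo $n$. The main tool is a theorem that turns slope-stable bundles on $M$ into Bridgeland semistable objects on $S$.

## Introduction

A moduli space of sheaves on a K3 surface is tied to the surface by its universal object. Let $S$ be a complex projective K3 surface, $N$ its algebraic Mukai lattice, and $v\in N$ a primitive vector with $v^2=2n-2\ge2$. For a $v$-generic stability condition $\sigma$ in Bridgeland's component $\operatorname{Stab}^\dagger(S)$, the moduli space $M=M_\sigma(v)$ is a projective hyperkähler $2n$-fold. It carries a Brauer class $\alpha$ and a $(1\boxtimes\alpha)$-twisted universal object $\mathcal F$, which induces a functor
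$$F\colon D^b(S)\to D^b(M,\alpha).$$
Addington [Ad] used $F$ to construct a new autoequivalence of the Hilbert scheme. Addington, Donovan and Meachan [ADM] did the same for certain moduli spaces of torsion sheaves.

As $\sigma$ varies, $M$ runs through all its smooth $K$-trivial birational models [BM2]. It is conjectured in [ADM] that, in the fine case, these models are related by derived equivalences that take one universal object to the other. We prove this for all $v$ and every pair of generic stability conditions.

**Theorem A.** *Let $\sigma,\sigma'\in\operatorname{Stab}^\dagger(S)$ be $v$-generic, and let $\mathcal F,\mathcal F'$ be twisted universal objects for $M=M_\sigma(v)$ and $M'=M_{\sigma'}(v)$. Then there is a Fourier–Mukai equivalence $\Phi\colon D^b(M,\alpha)\to D^b(M',\alpha')$ with $(\mathrm{id}\boxtimes\Phi)\mathcal F\cong\mathcal F'$. In particular $F'\cong\Phi\circ F$.*

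The theorem has content even when $M\cong M'$, since crossing a totally semistable wall can leave the variety unchanged while replacing every object that it parametrizes.

The Mukai vector can also be changed, and we determine by how much. Recall that $M$ is fine when $\langle v,N\rangle=\mathbb Z$.

**Theorem B.** *Let $M=M_\sigma(v)$ and $M'=M_{\sigma'}(v')$ be two moduli spaces as above, both of dimension $2n$. If there is a Fourier–Mukai equivalence $\Phi\colon D^b(M,\alpha)\to D^b(M',\alpha')$ with $(\mathrm{id}\boxtimes\Phi)\mathcal F\cong\mathcal F'$, then*
$$v'\equiv\pm v \pmod{nN}.$$
*The converse holds if one of $M$ and $M'$ is fine, or if $S$ has Picard rank at least 2.*

Thus every moduli space with $v\equiv\pm(1,0,1)$ mod $n$ has the same universal functor as $\operatorname{Hilb}^n(S)$. We do not prove the converse in full when $S$ has Picard rank 1 and neither space is fine; Proposition 4.3 says what we obtain there.

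If an autoequivalence $g$ of $D^b(S)$ preserves $\operatorname{Stab}^\dagger(S)$, then $(g\boxtimes\mathrm{id})\mathcal F$ is a universal object for $M_{g\sigma}(gv)\cong M$. So we get an analogue, for other moduli spaces, of Ploog's induced autoequivalences of Hilbert schemes [Pl].

**Corollary.** *Suppose that $M$ is fine or that $S$ has Picard rank at least 2, and let $g$ be as above. There is an autoequivalence $\Phi$ of $D^b(M,\alpha)$ with $(\mathrm{id}\boxtimes\Phi)\mathcal F\cong(g\boxtimes\mathrm{id})\mathcal F$ if and only if $gv\equiv\pm v$ mod $n$. In particular the $g$ that lift form a subgroup of finite index.*

### Earlier work

The conjecture is verified in [ADM] for the Mukai flop between $\operatorname{Hilb}^n(S)$ and a compactified Jacobian, when $S$ has Picard rank 1 and genus $n\le5$. Halpern-Leistner [HL] proved that birational moduli spaces are derived equivalent, and Addington and Takahashi [AT] constructed equivalences for certain stratified Mukai flops. Maulik, Shen, Yin and Zhang [MSYZ] treated all birational varieties of $K3^{[n]}$ type, with Brauer classes. To our knowledge none of these three works compares the universal objects.

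Our kernels are Markman's hyperholomorphic bundles [Ma3], which remain equivalences along twistor lines by an argument of Kapustka and Kapustka [KK]. From [MSYZ] we take the idea of crossing a wall by way of an auxiliary variety that does not see it.

### Outline of the argument

The difficulty is to recognize the image of $\mathcal F$ under one of Markman's equivalences as a family of stable objects. An $\alpha^{-1}$-twisted bundle $V$ on $M$ has a slope vector $z(V)\in N_{\mathbb Q}$, defined in §1.2. Let $Z$ be the central charge of $\sigma$, and $\ell_\sigma$ the ample class of Bayer and Macrì. In §2 we prove:

**Theorem C.** *Let $V$ be an $\alpha^{-1}$-twisted vector bundle on $M_\sigma(v)$ that is slope-stable for $\ell_\sigma$ and whose discriminant is a multiple of $c_2(M)$. Suppose that $z(V)\notin\mathbb Qv$ and $Z(z(V))/Z(v)\in\mathbb R$. Then $pr_{S*}(\mathcal F\otimes V)[n]$ is either zero or $\sigma$-semistable, of the same phase as the objects parametrized by $M$.*

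When $M$ is a surface, results of this kind go back to [BBH] and [Hu1]. We approximate $\sigma$ from two sides by stability conditions for which $M$ is a space of instantons on a twisted K3 surface, using a device from [MYY] and [BM1]. Verbitsky's vanishing theorem, applied on the product of that surface with $M$, bounds the Harder–Narasimhan phases from below on one side and from above on the other.

In §3 we deduce an equivalence taking $\mathcal F$ to $\mathcal F'$ when $v$ and $v'$ have the same phase, are congruent mod $n$, and satisfy a primitivity condition. In §4 we connect any two chambers by a chain of such equivalences. In §5 we show that the congruence is necessary.

## 1. Review of stability conditions and hyperholomorphic bundles

Throughout, $n\ge2$ and all functors are derived.

### 1.1. Stability conditions

Let $\Lambda=H^*(S,\mathbb Z)$, with the pairing $\langle a,a'\rangle=a_1a_1'-a_0a_2'-a_2a_0'$. The sublattice $N$ has signature $(2,\rho)$. A *root* is a class $a\in N$ with $a^2=-2$.

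The real and imaginary parts of a central charge are given by pairing with two vectors that span a positive plane in $N_{\mathbb R}$. The map $\sigma\mapsto Z$ is a local homeomorphism to $\operatorname{Hom}(N,\mathbb C)$ [Br]. We call two classes *aligned* at $\sigma$ if the ratio of their central charges is a positive real number.

If $u\ne0$ and $u^2\ge0$ then $Z(u)\neq0$, and we define $\omega(\sigma,u)\in N_{\mathbb R}$ by
$$\langle\omega(\sigma,u),-\rangle=\operatorname{Im}\big(Z(-)/Z(u)\big).$$
Its orthogonal complement has signature $(1,\rho)$. Hence two non-proportional aligned classes of non-negative square pair positively.

For primitive $u$, we call $\sigma$ *$u$-generic* if every semistable object of class $u$ is stable. The $u$-generic stability conditions form the complement of a locally finite set of walls. The moduli space and its universal object are constant on each chamber.

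**Lemma 1.1.** *Let $u\in N$ be primitive.*

(a) *If $u^2=0$ and $\sigma$ is not $u$-generic, then some root $a$ aligned with $u$ has $\langle a,u\rangle\le0$.*

(b) *If $u^2=2n-2$ and $\sigma$ is not $u$-generic, then there is a class $a\notin\mathbb Qu$ aligned with $u$ such that either $a$ is a root with $\langle a,u\rangle<0$, or $a^2\ge-2$ and $0\le\langle a,u\rangle\le2n-2$.*

(c) *If $u^2>0$ and a root $a$ aligned with $u$ has $\langle a,u\rangle<0$, then $\sigma$ is not $u$-generic.*

*Proof.* The Jordan–Hölder factors of a strictly semistable object have classes $a_i\notin\mathbb Qu$ with $a_i^2\ge-2$ and $\sum\langle a_i,u\rangle=u^2$. Those that are not roots pair positively with $u$. This gives (a) and (b). Part (c) is contained in [BM2, Thm. 5.7]. ∎

**Lemma 1.2.** *Let $u,b\in N$ be primitive, with $u^2=2n-2$, $b^2=0$ and $|\langle u,b\rangle|>4n^2$.*

(a) *The lattice $N\cap(\mathbb Qu+\mathbb Qb)$ contains no root, and no class $a\notin\mathbb Qu$ with $a^2\ge-2$ and $|\langle a,u\rangle|\le2n-2$.*

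(b) *A very general $\sigma$ at which $u$ and $b$ are aligned is generic for both.*

(c) *For fixed $u$ and varying $b$, the stability conditions in (b) are dense.*

*Proof.* The index of $\mathbb Zu+\mathbb Zb$ in this lattice divides $u^2$. So for any $a\notin\mathbb Qu$ in the lattice, $\langle a,u\rangle^2-a^2u^2$ is the square of an integer larger than $2n$. This rules out both kinds of class in (a).

For $\sigma$ as in (b), every class aligned with $u$ lies in this lattice, so Lemma 1.1 applies.

For (c), take any $\sigma$ and a real null vector aligned with $u$. Since $N$ contains a hyperbolic plane, the ray of this vector is a limit of rays of distinct primitive isotropic classes $b$. Then $\langle u,b\rangle\to\infty$, and smaller and smaller perturbations of $\sigma$ align $u$ with $b$. ∎

By a *cusp* we mean a primitive isotropic class $b$ together with a chamber $C$ for $b$. A cusp determines a twisted K3 surface $S_b$ whose derived category is identified with $D^b(S)$, in such a way that $b=(0,0,-1)$ is the class of $\mathcal O_x[-1]$ [BM1, §7]. The rank of a class $a$ on $S_b$ is $\langle a,b\rangle$.

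Up to the action of $\widetilde{GL}{}_2^+(\mathbb R)$, the chamber $C$ consists of the stability conditions $\sigma_{B,H}$ with $Z=\langle e^{B+iH},-\rangle$. Here $H$ is a real ample class, and no root of positive rank may have $Z\in\mathbb R_{\le0}$; this is automatic if $H^2>2$. The heart is the tilt of the category of twisted sheaves at the slope $B\cdot H$. The stable objects of phase 0 are the $\mathcal O_x[-1]$ and the $\mu_H$-stable bundles of slope $B\cdot H$. See [Br, §§6, 10, 11], [HMS, §3.1] and [Hu1, Prop. 2.2].

### 1.2. Cohomology of the universal object

Our varieties have $H^3(-,\mathbb Z)=0$, so a twisted complex can be untwisted by tensoring with a $C^\infty$ twisted line bundle. After this choice it has a Mukai vector $\operatorname{ch}\cdot\sqrt{\operatorname{td}}$ and, if its rank is non-zero, a slope $\mu=c_1/\operatorname{rank}$. If $\mu$ is of type $(1,1)$, taking determinants shows that the twisted line bundle has a holomorphic structure. In that case the untwisting can be done holomorphically.

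For a topological K-class $E$ on $S$ with Mukai vector $e$, the class $pr_{M*}\mathcal Hom(E,\mathcal F)$ has rank $-\langle e,v\rangle$. Let $\Theta(e)$ be its first Chern class. The restriction $\theta$ of $\Theta$ to $v^\perp\subset\Lambda$ is a Hodge isometry onto $H^2(M,\mathbb Z)$, and $\ell_\sigma=\theta(\omega(\sigma,v))$ is ample [BM1].

Let $V$ be an $\alpha^{-1}$-twisted complex of non-zero rank, untwisted compatibly with $\mathcal F$. We define $z=z(V)\in\Lambda_{\mathbb Q}$ by $\langle z,v\rangle=1$ and $\Theta(z)=\mu(V)$. This does not depend on the untwisting. When $\langle e,v\rangle\ne0$ we have
$$\mu\big(pr_{M*}\mathcal Hom(E,\mathcal F)\otimes V\big)=\theta\big(z-e/\langle e,v\rangle\big). \tag{1.1}$$
Taking $E$ algebraic shows that $z\in N_{\mathbb Q}$.

Let $F^t\colon H^*(M,\mathbb Q)\to\Lambda_{\mathbb Q}$ be the action of $pr_{S*}(\mathcal F\otimes-)$ on Mukai vectors. We use two known results.

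*Universality* ([Ma1], in the form given in [Ob, §§2.1–2.2]). Let $M_0$ be a second moduli space, on a K3 surface with Mukai lattice $\Lambda_0$. Let $g\colon\Lambda_{0,\mathbb C}\to\Lambda_{\mathbb C}$ be an isometry with $gv_0=v$. Then
$$F^t\big(e^{\Theta(gz)}\big)=g\,F_0^t\big(e^{\Theta_0(z)}\big)\qquad\text{whenever }\langle z,v_0\rangle=1. \tag{1.2}$$

*Taelman's theorem* ([Ta, Thms. 4.8, 4.9]; see [Bo, §2.2] for the twisted case). On the quadric $\xi^2=2rt$ in $\mathbb Q\oplus H^2(M,\mathbb Q)\oplus\mathbb Q$ there is a homogeneous polynomial map $\mathbf e$ of degree $n$ to $H^*(M,\mathbb Q)$ with
$$\mathbf e(r,\xi,t)=n!\,r^ne^{\xi/r}\qquad\text{for }r\neq0.$$
A twisted derived equivalence between varieties of $K3^{[n]}$ type preserves the subalgebra generated by $H^2$. It takes the class of a point to a rational multiple of some $\mathbf e(r,\xi,t)$. In particular, if the image of a point has non-zero rank, then its Mukai vector is $\operatorname{rank}\cdot\,e^\mu$, so its discriminant is a multiple of $c_2(M)$.

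### 1.3. Hyperholomorphic bundles

For a twisted bundle $V$, let $\kappa(V)$ be the degree-4 part of $\operatorname{ch}(V)e^{-\mu}/\operatorname{rank}V$. It is a multiple of the discriminant. On a compact hyperkähler manifold, possibly a product, $V$ is *projectively hyperholomorphic* if it has a Hermitian metric whose trace-free curvature is $SU(2)$-invariant.

By Verbitsky [Ve1], a slope-stable bundle with $SU(2)$-invariant $\kappa(V)$ is projectively hyperholomorphic. It then deforms along the twistor line as a stable twisted bundle. If the whole curvature of an untwisted bundle is invariant, then the dimensions of its cohomology groups are constant along the twistor line [Ve1, Cor. 8.1].

Suppose that $M$ consists of $\mu_H$-stable bundles on a twisted K3 surface $S_b$. It is then a moduli space of $PU(r)$-instantons, and its $L^2$ metric is hyperkähler. The universal connection makes $\mathcal F$ projectively hyperholomorphic on $S_b\times M$. See [BJ, Thm. 4]; the curvature computation there applies equally to $PU(r)$. The mixed Künneth component of $\kappa(\mathcal F)$ is a multiple of $\theta$ on $\{v,b\}^\perp\cong H^2(S_b)$, and it is $SU(2)$-invariant. Hence the Kähler class of $M$ is a positive multiple of $\ell_\sigma$, where $\sigma=\sigma_{B,H}$ aligns $v$ with $b$.

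The next lemma is a form of Verbitsky's vanishing theorem [Ve2].

**Lemma 1.3.** *Let $W$ be a Hermitian holomorphic bundle on a compact hyperkähler manifold of complex dimension $2m$. Suppose that $i$ times its curvature is an $SU(2)$-invariant form plus $c\,\omega_I\cdot\mathrm{id}$, where $\omega_I$ is the Kähler form and $c$ is a constant. If $c>0$ then $H^q(W)=0$ for $q>m$. If $c<0$ then $H^q(W)=0$ for $q<m$.*

*Proof.* Identify $(0,*)$-forms with spinors. Clifford multiplication by the three Kähler forms generates a parallel unitary action of $SU(2)$. This action commutes with Clifford multiplication by invariant 2-forms, and $(0,q)$-forms have weight $q-m$.

The Weitzenböck formula therefore reads $\Delta_{\bar\partial}=A+c'(q-m)$, where $A$ commutes with $SU(2)$ and $c'$ is a positive multiple of $c$. Let $s$ be a harmonic $(0,q)$-form, and let $w\in SU(2)$ be the Weyl element, which reverses weights. Then $\Delta_{\bar\partial}(ws)=-2c'(q-m)\,ws$. Since $\Delta_{\bar\partial}\ge0$, we get $s=0$ whenever $c(q-m)>0$. ∎

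On an irreducible hyperkähler manifold, a harmonic $(1,1)$-form is an invariant form plus a constant multiple of $\omega_I$. So the lemma applies there to every untwisted projectively hyperholomorphic bundle, and $c$ has the sign of the degree.

The lemma also applies on a product of two irreducible factors, *provided that the degrees along the two factors have the same sign*. Indeed, rescaling the two metrics separately makes the two constants equal, and does not change which forms are invariant.

## 2. Stability of the transform

*Proof of Theorem C.* Put $z=z(V)$ and $G=pr_{S*}(\mathcal F\otimes V)[n]$, and assume $G\ne0$. Since $z\notin\mathbb Qv$, the function
$$c(\sigma')=\langle z,\omega(\sigma',v)\rangle$$
takes both signs in every neighbourhood of its zero $\sigma$. By Lemma 1.2 we can choose $\sigma'$ arbitrarily close to $\sigma$, with $c(\sigma')$ of either sign, such that $\sigma'$ lies in the chamber of a cusp $b$ and aligns $b$ with $v$. Stability of $V$ is an open condition, so we may assume that $V$ is stable for $\ell_{\sigma'}$.

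Work on $S_b$, and normalize $\sigma'=\sigma_{B,H}$ so that the objects in $M$ have phase 0. They are then $\mu_H$-stable bundles of slope $\nu=B\cdot H$. By §1.3, both $\mathcal F$ and $V$ are projectively hyperholomorphic for the instanton metric on $M$. By (1.1), the degree of $\mathcal F|_{x\times M}\otimes V$ has the sign of $c(\sigma')$.

Let $A$ be any $\mu_H$-stable twisted bundle on $S_b$. Then $A^\vee\otimes\mathcal F\otimes V$ is an untwisted projectively hyperholomorphic bundle on the $(2n+2)$-fold $S_b\times M$. Its degree along $S_b$ has the sign of $\nu-\mu_H(A)$, and
$$\operatorname{Ext}^i(A,G)=H^{n+i}(S_b\times M,\ A^\vee\otimes\mathcal F\otimes V).$$

Suppose that $c(\sigma')>0$. Lemma 1.3 on the slices $x\times M$ shows that $\mathcal H^i(G)=0$ for $i>0$. On the product it shows that
$$\operatorname{Hom}(G,A)=\operatorname{Ext}^2(A,G)^*=0\qquad\text{if }\mu_H(A)<\nu.$$
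Thus $\mathcal H^0(G)$ has no stable torsion-free quotient of slope less than $\nu$, since we could take $A$ to be its double dual. So all Harder–Narasimhan phases of $\mathcal H^0(G)$ are $\ge0$. Every sheaf has phases in $(-1,1]$, so all phases of $G$ are $\ge0$.

Suppose that $c(\sigma')<0$. Lemma 1.3 on the slices shows that $G$ is locally a complex of vector bundles in degrees $\ge0$. Thus $\mathcal H^0(G)$ is reflexive, hence locally free. On the product the lemma shows that $\operatorname{Hom}(A,G)=0$ if $\mu_H(A)>\nu$. A saturated subsheaf of $\mathcal H^0(G)$ is locally free, so $\mathcal H^0(G)$ has no subsheaf of slope greater than $\nu$. Hence all phases of $G$ are $\le0$.

The largest and smallest phases of $G$ are continuous functions of the stability condition. Letting $\sigma'$ tend to $\sigma$ from each side, we find that at $\sigma$ both equal the phase of the objects in $M$. ∎

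## 3. Moduli spaces of the same phase

Write $(v,\sigma)\sim(v',\sigma')$ if some Fourier–Mukai equivalence takes the universal object of $M_\sigma(v)$ to that of $M_{\sigma'}(v')$. The shift functor gives $(v,\sigma)\sim(-v,\sigma)$.

**Proposition 3.1.** *Let $v$ and $v'=v+nky$ be primitive classes of square $2n-2$, where $k\geq1$ and $\mathbb Zv+\mathbb Zy$ is a primitive rank-2 sublattice of $N$. If $\sigma$ is generic for both classes and aligns them, then $(v,\sigma)\sim(v',\sigma)$.*

Write $y^2=-2d$, so that $\langle v,y\rangle=nkd=-\langle v',y\rangle$. Alignment gives $\langle v,v'\rangle>v^2$, so $d>0$. If $d=1$, then one of the roots $\pm y$ contradicts Lemma 1.1(c) for $v$ or for $v'$. Hence $d\ge2$. Put $r=k^2d$.

To apply Theorem C we need a kernel that is stable for a Kähler class orthogonal to the projection of $y$ to $v^\perp$. Such a class is not generic, so we cannot simply quote [Ma3]. We run Markman's construction on a specially chosen surface, and then deform without leaving that hyperplane.

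### 3.1. A model on Hilbert schemes

Let $S_0$ be a K3 surface with $\operatorname{NS}(S_0)=\mathbb Zh\oplus\mathbb Zc$, where $h$ is ample, $h^2=2$, $h\cdot c=0$ and $c^2=-2d(r+1)$. Put
$$v_0=(1,0,1-n),\qquad y_0=(kd,\,c,\,-kd),\qquad u=(r,\,kc,\,-r-1).$$
Then $v_0,y_0$ span a primitive sublattice with the same Gram matrix as $v,y$. The class $u$ is primitive and isotropic, and
$$v_0+nky_0=(1,0,1)+nu.$$

Every $\mu_h$-semistable sheaf of class $u$ is $\mu_h$-stable and locally free. To see this, write $u=\sum a_i-(0,0,l)$, where $l\ge0$ and the $a_i$ are the classes of the double duals of its stable factors. For such a class $a=(r',jc,s')$ we have
$$r'\langle u,a\rangle=(r+1)(r'-jkd)^2+r\,a^2/2.$$
Since $a^2\ge-2$, this is positive if $r'\ne jkd$. If $r'=jkd$ then $2d$ divides $a^2$, so $a^2\ge0$. Thus $\langle u,a\rangle\ge0$, with equality only if $a\in\mathbb Qu$. Now $0=u^2=\sum\langle u,a_i\rangle+lr$ proves the claim.

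These bundles have $\chi=-1$ and $h^0=h^2=0$. So they form a fine moduli space $S_1$, which is a K3 surface. We normalize the universal bundle $\mathcal U$ so that the equivalence $\Psi\colon D^b(S_0)\to D^b(S_1)$ with kernel $\mathcal U[1]$ takes $\mathcal O$ to $\mathcal O$. For $r=2$ this is the transform of [BBH].

Let $M_0=\operatorname{Hilb}^n(S_0)$ and $X_0=\operatorname{Hilb}^n(S_1)$. Let $\pi_i$ and $\varpi_i$ be the maps from the isospectral Hilbert scheme of $S_i$ to $\operatorname{Hilb}^n(S_i)$ and to $S_i^n$. The map $\pi_i$ is finite, flat and Gorenstein, and $K_i=(\pi_{i*}\varpi_i^*)^{\mathfrak S_n}$ is an equivalence from $D^b_{\mathfrak S_n}(S_i^n)$ [BKR, Ha, Kr]. Put
$$\Phi_0=K_1\circ\Psi^{\boxtimes n}\circ K_0^{-1}\colon D^b(M_0)\to D^b(X_0).$$
Since $K_0^{-1}=\varpi_{0*}\pi_0^!$, the kernel of $\Phi_0$ is $V_0[n]$, where
$$V_0=\Big((\pi_0\times\pi_1)_*\big(\omega_{\pi_0}\otimes(\varpi_0\times\varpi_1)^*\mathcal U^{\boxtimes n}\big)\otimes\operatorname{sgn}\Big)^{\mathfrak S_n}.$$
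This is a vector bundle of rank $n!\,r^n$. The sign comes from the odd shift in $\Psi$.

On both Hilbert schemes we write $H^2=H^2(S_i)\oplus\mathbb Z\delta$, where $2\delta$ is the exceptional divisor. For the universal ideal sheaf $\mathcal I$ on $S_0\times M_0$ we have $\Theta_0(e)=e_1+e_0\delta$. Let $\lambda_0$ be the image under $\theta_0$ of the projection of $y_0$ to $v_0^\perp$.

**Lemma 3.2.**

(a) *The object $(\mathrm{id}\boxtimes\Phi_0)\mathcal I$ is the image of the universal ideal sheaf on $S_1\times X_0$ under the transposed equivalence $\Psi^t$. Its fibres over $X_0$ have class $v_0+nky_0$.*

(b) *For $\zeta\in X_0$ we have $z(V_{0,\zeta})=ky_0/r-v_0/2$.*

(c) *The class $\kappa(V_0)$ is a linear combination of $c_2(M_0)$, $c_2(X_0)$, and the class of a Hodge isometry $\psi\colon H^2(M_0,\mathbb Q)\to H^2(X_0,\mathbb Q)$.*

(d) *There is a Kähler class $\ell_0$ on $M_0$ with $\ell_0^\perp\cap\operatorname{NS}(M_0)_{\mathbb Q}=\mathbb Q\lambda_0$, such that $\psi\ell_0$ is Kähler and $V_0$ is stable for $(\ell_0,t\psi\ell_0)$ when $t\gg0$.*

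*Proof.* (a) The quotient of the isospectral Hilbert scheme by $\mathfrak S_{n-1}$ is the universal subscheme. So the ideal sheaf functor is $K_i\circ J_i$, where
$$J_i(E)=\operatorname{cone}\Big(\operatorname{RHom}(\mathcal O,E)\otimes\mathcal O^{\boxtimes n}\to\bigoplus_j pr_j^*E\Big)[-1];$$
compare [Kr]. Since $\Psi(\mathcal O)=\mathcal O$, we have $\Psi^{\boxtimes n}J_0\cong J_1\Psi$. This also holds for the kernels, because the equivariant map defining the cone is unique up to a scalar. Finally, $\Psi^t$ takes $\mathcal O$ to $\mathcal O$, and takes a point to an object of class $-u$.

(b) For general $\zeta$ we have
$$V_{0,\zeta}=\pi_{0*}\big(\omega_{\pi_0}\otimes\varpi_0^*(E_1\boxtimes\dots\boxtimes E_n)\big), \tag{3.1}$$
where the $E_j$ are distinct bundles of class $u$. The bundle $\pi_{0*}\mathcal O$ has slope $-\delta/2$. So (3.1) has slope $kc/r+\delta/2$, which equals $\Theta_0(ky_0/r-v_0/2)$.

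(c) The pure Künneth components are given by Taelman's theorem. The mixed component is computed in [Ma3, Cor. 7.3]. We check it directly, since the sign of $\delta$ matters.

The mixed component of $\kappa(\mathcal U)$ is $-\psi_0/r$, where $\psi_0\colon H^2(S_0,\mathbb Q)\to H^2(S_1,\mathbb Q)$ is Mukai's isometry. The class $\psi_0(h)$ is the Donaldson class, which is ample because $S_1$ consists of $\mu_h$-stable bundles. We claim that the mixed component of $\kappa(V_0)$ is $-\psi/nr$, where $\psi$ extends $\psi_0$ by $\delta\mapsto\delta$.

The second homology of each Hilbert scheme is spanned by 2-cycles $D_i$ along which one point moves, together with a curve $\Gamma_i$ that is a general fibre of the exceptional divisor. Here $\delta\cdot\Gamma_i=-1$.

On $D_0\times D_1$ the bundle $V_0$ is a sum of $n!$ bundles of the same rank and slope. Of these, $(n-1)!$ are sums of copies of $\mathcal U$, and the others are exterior products. This gives the factor $1/n$. On $D_0\times\Gamma_1$ and $\Gamma_0\times D_1$, the K-class of $V_0$ is a sum of exterior products whose factors on $D_i$ all have the same slope. So $\kappa$ vanishes there.

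On $\Gamma_i$ we have $\pi_{i*}\mathcal O=\operatorname{Ind}_{\mathfrak S_2}^{\mathfrak S_n}(\mathcal O\oplus\mathcal O(1)\otimes\operatorname{sgn})$. Apply Mackey's formula on $\Gamma_0\times\Gamma_1$. The free double cosets give exterior products, which contribute nothing. Each of the other $(n-2)!$ double cosets gives $r^{n-2}$ copies of the K-class
$$\textstyle\bigwedge^2\mathbb C^r\otimes\big(\mathcal O\oplus\mathcal O(-1,1)\big)\ \oplus\ \operatorname{Sym}^2\mathbb C^r\otimes\big(\mathcal O(-1,0)\oplus\mathcal O(0,1)\big).$$
All these terms have slope $(-\frac12,\frac12)$, and we find
$$\int_{\Gamma_0\times\Gamma_1}\kappa(V_0)=\frac{(n-2)!\,r^{n-2}}{n!\,r^n}\cdot\frac r2=\frac1{nr(2n-2)}.$$
The Beauville–Bogomolov form identifies $\Gamma_i$ with $\delta/(2n-2)$, which has square $-1/(2n-2)$. This proves the claim.

(d) Choose a rational ample class $A=mh+\tau c-\delta$ orthogonal to $\lambda_0$. Let $\ell_0=h+\varepsilon A$, with $\varepsilon>0$ small and irrational. Then $\ell_0$ and $\psi\ell_0$ are Kähler, and $\ell_0^\perp$ is as stated.

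Away from the diagonals, (3.1) pulls back to $\bigoplus_{w\in\mathfrak S_n}E_{w(1)}\boxtimes\dots\boxtimes E_{w(n)}$ on $S_0^n$. The summands are pairwise non-isomorphic stable bundles of equal slope, and $\mathfrak S_n$ permutes them transitively. Hence every subsheaf of (3.1) of intermediate rank has strictly smaller slope for the nef class $h$. By integrality the gap is uniform.

The degrees of subsheaves against the classes $h^iA^{2n-1-i}$ are bounded above. So a uniform gap persists for $\ell_0$ if $\varepsilon$ is small. Degrees of subsheaves along $X_0$ are bounded above too, so $V_0$ is stable for $t\gg0$. ∎

### 3.2. Deforming the model

*Proof of Proposition 3.1.* Perturb $\sigma$, keeping $v$ and $v'$ aligned, so that every class aligned with them lies in $\mathbb Qv+\mathbb Qy$.

By [Ni, Thm. 1.14.4] there is an isometry $g\colon\Lambda_0\to\Lambda$ with $gv_0=v$ and $gy_0=y$. Put $\gamma=\theta g\theta_0^{-1}$. We may assume that $\gamma$ preserves orientations, after composing $g$ with the reflection in a vector of square 2 orthogonal to $v$ and $y$. Then $\gamma$ is a parallel transport operator [Ma2, Thm. 9.8]. Since $\langle v,\Lambda\rangle=\mathbb Z$, we can untwist $\mathcal F$ so that $\Theta g=\gamma\Theta_0$.

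Put $\lambda=\gamma\lambda_0$, and use $\gamma$ to identify the second cohomology groups. The lattice $\lambda^\perp$ has signature $(3,19)$. The twistor lines of $(M_0,\ell_0)$ and $(M,\ell_\sigma)$ lie in its period domain, and their very general points have $\operatorname{NS}_{\mathbb Q}=\mathbb Q\lambda$. Join these two lines by a chain of twistor lines in that period domain, meeting at points with $\operatorname{NS}_{\mathbb Q}=\mathbb Q\lambda$; compare [Hu3, Ch. 7, §3].

We deform $(M_0,X_0,V_0)$ along this chain, using $\psi$ to match the hyperkähler structures on the two factors. By Lemma 3.2(c), the class $\kappa$ is $SU(2)$-invariant for every such matched structure. Lemma 3.2(d) lets us start.

At a junction, all rational $(1,1)$-classes have degree zero for the current Kähler classes. So neither factor contains a curve, and both Kähler cones equal the positive cones [Hu2]. Moreover, stability of the kernel just means that it has no subsheaf of intermediate rank. This condition does not change when we choose a new Kähler class in $\lambda^\perp$, so we can continue along the next line.

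At the end of the chain, the Torelli theorem [Ma2, Thm. 1.3] identifies the first factor with $M$, compatibly with $\gamma$ and with the Kähler class $\ell_\sigma$. The second factor $X$ is projective, because $\psi$ is a Hodge isometry. We obtain a projectively hyperholomorphic twisted bundle $V$ on $M\times X$, of which $V_0$ is a topological untwisting.

The dimensions of $\operatorname{Ext}^i(V_\zeta,V_{\zeta'})$ are constant along the chain. So, as in [KK], the kernel $V[n]$ induces an equivalence $\Phi$ by the criterion of [Că, Thm. 3.2.1]. Each $V_\zeta$ is polystable for $\ell_\sigma$ and simple, hence stable.

By Lemma 3.2(b) we have $\mu(V_\zeta)=\Theta(z)$, where
$$z=ky/r-v/2\in N_{\mathbb Q}.$$
Thus for algebraic $E$ the slope (1.1) is of type $(1,1)$. By §1.2 we may regard $V$ as $(\alpha^{-1}\boxtimes\beta)$-twisted for some Brauer class $\beta$ on $X$, with $z(V_\zeta)=z$. Put $\mathcal G=(\mathrm{id}\boxtimes\Phi)\mathcal F$. Theorem C applies to every $V_\zeta$, so every fibre $\mathcal G_\zeta$ is zero or semistable of the phase of $v$.

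It remains to compute cohomology classes. Let $\xi\in H^{\ge4n-2}(X_0,\mathbb Q)$. It lies in the subalgebra generated by $H^2$. By Taelman's theorem, $\Phi_0^t\xi$ is a linear combination of classes $e^{\Theta_0(z_i)}$ with $\langle z_i,v_0\rangle=1$. Parallel transport and (1.2) give
$$F^t\Phi^t\xi=g\,F_0^t\Phi_0^t\xi.$$

Take $\xi$ to be the class of a point. By Lemma 3.2(a), $\mathcal G_\zeta$ has class $v'$, so it is stable. Hence $\mathcal G$ is classified by a morphism $f\colon X\to M_\sigma(v')$.

Now take $\xi\in H^{4n-2}$. We see that the Mukai homomorphism $v'^\perp\to H^2(X,\mathbb Z)$ of $\mathcal G$ is transported from that of the model, so it is an isometry. Thus $f^*$ is an isometry on $H^2$, and $f$ has degree 1 by the Fujiki relation. A birational morphism between smooth projective $K$-trivial varieties is an isomorphism. So $\mathcal G$ is a universal object for $M_\sigma(v')$. ∎

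## 4. Crossing walls

Fix $v$, and let $\mathcal V$ be the set of primitive $u\in N$ with $u^2=2n-2$ and $u\equiv v$ mod $n$. We first arrange the primitivity required in Proposition 3.1. Then we produce classes in $\mathcal V$ with large chambers.

### 4.1. Congruences

For distinct $u,u'\in\mathcal V$, write $u'-u=nky$ with $y$ primitive. We call $u$ and $u'$ *transverse* at a prime $p$ if $u$ and $y$ are linearly independent mod $p$. This condition is symmetric and $p$-adically open. The primitivity hypothesis of Proposition 3.1 is transversality at every prime.

Let $\Sigma$ be the set of primes dividing $2n-2$. From $2\langle u,y\rangle=-nky^2$ we obtain:
$$\text{if $u,u'$ are not transverse at $p\notin\Sigma$, then $u'\equiv-u$ mod $p$.}\tag{4.1}$$
In particular this cannot happen if $p\mid n$. We call $u$ and $u'$ *neighbours* if they are transverse at every $p\in\Sigma$. Let $\mathcal V_0\subset\mathcal V$ be the set of classes joined to $v$ by a chain of neighbours.

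**Lemma 4.1.**

(a) *Every $u\in\mathcal V$ has neighbours $u'$ that are arbitrarily close to $u$ at the primes in $\Sigma$. We may also require $u'$ to be transverse to two given elements of $\mathcal V$ at finitely many given primes outside $\Sigma$. For a given isotropic $b\neq0$, we may further require $\langle u',b\rangle$ to be arbitrarily large, of either sign.*

(b) *If $\langle v,N\rangle=\mathbb Z$ or $\rho\ge2$, then $\mathcal V_0=\mathcal V$.*

*Proof.* For isotropic $e\in N$ and $m\in e^\perp\cap N$, consider the Eichler transvection
$$T(e,m)\colon a\mapsto a+\langle a,e\rangle m-\langle a,m\rangle e-\tfrac12m^2\langle a,e\rangle e.$$
The group generated by all the $T(e,nm)$ preserves $\mathcal V$. Scaling the vectors $m$ and using the Chinese remainder theorem, we can approximate given elements of this group independently at finitely many primes.

We also record the following. Suppose that $\langle u,-\rangle$ is non-zero mod $p$. Isotropic classes generate $N$, so we can choose a primitive $e$ with $p\nmid\langle u,e\rangle$, and then $m$ independent of $e$ mod $p$. We have
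$$\big(T(e,tnm)u-u\big)/n\ \equiv\ t\langle u,e\rangle m\pmod e. \tag{4.2}$$
This vector takes $p$ different values mod $p$ as $t$ varies. It is orthogonal to $e$, so for $p\nmid t$ it does not lie in $\mathbb F_pu$.

(a) Let $p\in\Sigma$, and choose a primitive $y\in u^\perp$ independent of $u$ mod $p$. The derivatives of the transvections span $\mathfrak{so}(N_{\mathbb Q})$. So some product $\prod T(e_i,tnm_i)$ takes $u$ to $u+tcy+O(t^2)$, with $c\ne0$. If $t$ is a high power of $p$, this class is close to $u$ and transverse to it at $p$.

At a prime outside $\Sigma$ that does not divide $n$, we must avoid two residues by (4.1). Since $p\ge3$, this is possible by (4.2).

Finally, the function $e\mapsto\langle u,e\rangle\langle e,b\rangle$ takes both signs on the null cone, since it changes sign across $u^\perp$. Choose $e$ accordingly, choose $m$ with $m^2>0$, and apply $T(e,tnm)$ with $t$ highly divisible.

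(b) Given $v'\in\mathcal V$ other than $v$, we find a common neighbour of $v$ and $v'$. Fix $p\in\Sigma$. If $(v'-v)/n\notin\mathbb F_pv$, then any class close to $v$ and transverse to it at $p$ is also transverse to $v'$. Otherwise, any $u$ with
$$(u-v)/n\notin\mathbb F_pv \tag{4.3}$$
is transverse to both. If $\langle v,N\rangle=\mathbb Z$, then (4.2) provides such a $u$ in the orbit of $v$, and we can combine the primes.

If $\rho\ge2$, strong approximation holds for the quadric $u^2=2n-2$, so it is enough to satisfy (4.3) over $\mathbb Z_p$. If $p\nmid n$, use $(1,0,1-n)$ or $(1,D,\frac12D^2+1-n)$, where $D$ is a primitive divisor class.

The remaining case is $p=2$ with $n$ even. By (4.2) we may assume that $\langle v,N\rangle\subset2\mathbb Z$. Since $v^2\equiv2$ mod 4, we then have $N\otimes\mathbb Z_2=\mathbb Z_2v\oplus v^\perp$. The second summand has rank at least 3, so it contains a primitive $x$ with $4\mid x^2$. Take $u=tv+nx$, where $t^2=1-n^2x^2/v^2$ and $t\equiv1$ mod $n$. ∎

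### 4.2. Classes near a cusp

Let $(b,C)$ be a cusp. For an open convex subcone $\mathcal N$ of the ample cone of $S_b$, let $C_{\mathcal N}\subset C$ be the locus where $H\in\mathcal N$. It is connected.

**Lemma 4.2.** *Let $H_0$ be a real ample class on $S_b$. Let $w_1,w_2\in\mathcal V_0$ have positive rank and be equal or neighbours. Then there are a cone $\mathcal N\ni H_0$ and classes $u_j\in\mathcal V_0$, indexed by a two-sided arithmetic progression, with the following properties for $|j|\gg0$.*

(a) *The class $u_j$ is transverse to $w_1$ and $w_2$ at every prime.*

(b) *The vectors $u_j/j^2$ tend to a positive multiple of $b$. On any given compact subset of $C$, the argument of $Z(u_j)/Z(b)$ has the sign of $-j$.*

(c) *Any given compact subset of $C_{\mathcal N}$ is $u_j$-generic.*

*Proof.* By Lemma 4.1(a), choose $u_0\in\mathcal V_0$ transverse to $w_1$ and $w_2$ at the primes in $\Sigma$ and at the primes dividing their ranks. Choose it of rank $-R$, where $R$ exceeds $4n^2$ and both of these ranks. Write $u_0=-R(1,\mu,*)$.

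Call a real ample class $H'$ *bad* if $(0,H',H'\cdot\mu)$ is orthogonal to some $a\in N$ with
$$a\notin\mathbb Qu_0+\mathbb Qb,\qquad a^2\ge-2,\qquad|\langle a,u_0\rangle|\le R.$$
The bad classes form a locally finite union of hyperplanes, because such an $a$ has bounded projection to the positive plane spanned by $u_0$ and $(0,H',H'\cdot\mu)$.

Choose a primitive ample class $L\in(b^\perp\cap N)/\mathbb Zb$, in a general direction close to $H_0$, such that
$$H'=2\frac{L\cdot H}{L^2}L-H$$
is ample and not bad for $H=H_0$. The same then holds for $H$ in a small cone $\mathcal N$. Lift $L$ to $b^\perp\cap N$, let $g_j=T(b,jL)$, which is multiplication by $e^{jL}$, and put $u_j=g_ju_0$.

(a) Take $j$ divisible by $n$ and by high powers of the primes already considered. By (4.1), the only other primes that matter are the finitely many $p\nmid n$ dividing the rank of some $u_0+w_i$. These do not divide $R$, so $u_j$ takes $p\ge3$ values mod $p$. A congruence on $j$ therefore avoids $-w_1$ and $-w_2$.

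(b) This follows from $Z(b)=1$ and
$$Z(u_j)=\tfrac R2\,(jL+\mu-B-iH)^2-\tfrac{n-1}R.$$

(c) Suppose that $\sigma_{B_j,H_j}$ is not $u_j$-generic, for a sequence with $|j|\to\infty$ that converges to $\sigma_{B,H}\in C_{\mathcal N}$. Put $|H|=\sqrt{H^2}$ and
$$\eta_j+i\omega_j=e^{i\varphi_j}e^{B_j+iH_j}/|H_j|,\qquad\varphi_j=-\arg Z(u_j)\sim\frac{2L\cdot H}{jL^2}.$$
The vectors $\eta_j,\omega_j$ are orthonormal. We have $\langle\omega_j,u_j\rangle=0$, and $\langle\eta_j,u_j\rangle$ grows like $j^2$. Expanding $e^{i\varphi_j}e^{B_j-jL+iH_j}$ gives
$$g_j^{-1}\omega_j\to\omega_\infty:=-\frac{(0,H',H'\cdot\mu)}{|H|},\qquad \frac{g_j^{-1}\eta_j}{j^2}\to-\frac{L^2}{2|H|}\,b.$$

Let $a_j$ be the class provided by Lemma 1.1(b). If $0\le\langle a_j,u_j\rangle\le2n-2$ infinitely often, then $g_j^{-1}a_j$ is bounded, so it is constant along a subsequence. This constant class is orthogonal to $\omega_\infty$. By Lemma 1.2(a) it makes $H'$ bad, which is a contradiction.

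So we may assume that $a_j$ is a root with $\langle a_j,u_j\rangle<0<\langle a_j,\eta_j\rangle$. It is then orthogonal to the positive plane $\Pi_j$ spanned by $\eta_j+t_ju_j$ and $\omega_j$, for some $t_j>0$. This plane contains a vector of rank zero whose divisor component is
$$H_j/H_j^2+t_j\big(RH'/|H|+o(1)\big).$$
That class is ample, so the root $a_j$ cannot have rank zero.

Let $b_\Pi$ denote the projection of $b$ to a positive plane $\Pi$. For a root $a\perp\Pi$, the Cauchy–Schwarz inequality in $\Pi^\perp$ gives
$$\langle a,b\rangle^2\le2\,b_\Pi^2. \tag{4.4}$$
Hence
$$\frac12\le\langle b,\omega_j\rangle^2+\frac{\langle b,\eta_j+t_ju_j\rangle^2}{(\eta_j+t_ju_j)^2}\le o(1)+\text{const}\cdot\frac{(1+t_j)^2}{t_j\,j^2}.$$
Along a subsequence, either $t_jj^2$ or $j^2/t_j$ is therefore bounded.

In the first case, a subsequence of the $\Pi_j$ converges to the plane of $e^{B+i\tau H}$ for some $\tau\ge1$. This plane is orthogonal to a root, which we may take to have positive rank. That root has $Z\in\mathbb R_{\le0}$ at $\sigma_{B,H}$, contradicting $\sigma_{B,H}\in C$.

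In the second case, a subsequence of the $g_j^{-1}\Pi_j$ converges to the span of $u_0-tb$ and $\omega_\infty$ for some $t\ge0$. This plane is orthogonal to a root $a$ of rank $a_0\ne0$. By (4.4) we have $a_0^2\le R^2/(n-1+tR)$, so $|\langle a,u_0\rangle|=t|a_0|\le R$. By Lemma 1.2(a), this again makes $H'$ bad. ∎

### 4.3. Connecting the chambers

**Proposition 4.3.** *All pairs $(u,\sigma)$, with $u\in\mathcal V_0$ and $\sigma\in\operatorname{Stab}^\dagger(S)$ generic for $u$, are equivalent under $\sim$.*

This contains Theorem A. Together with Lemma 4.1(b), it gives the converse statement in Theorem B.

*Proof.* For a cusp $(b,C)$, let $\mathcal B(b,C)$ be the set of pairs $(w,\sigma)$ such that $w\in\mathcal V_0$, $\langle w,b\rangle>4n^2$, and $\sigma\in C$ is $w$-generic and aligns $w$ with $b$. By Lemma 1.2(c), every pair in the proposition belongs to some $\mathcal B(b,C)$ after a small perturbation of $\sigma$.

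*Step 1: the members of $\mathcal B(b,C)$ are equivalent to each other.* Let $w_1,w_2\in\mathcal V_0$ have rank greater than $4n^2$ and be equal or neighbours. Apply Lemma 4.2 with any $H_0$.

Suppose that $(w_i,\sigma)\in\mathcal B(b,C)$ with $\sigma\in C_{\mathcal N}$. For $|j|\gg0$, a small perturbation of $\sigma$ aligns $w_i$ with $u_j$, and is generic for both. So $(w_i,\sigma)\sim(u_j,\sigma)$ by Proposition 3.1. Any two points of $C_{\mathcal N}$ are joined by a path, which lies in a single $u_j$-chamber for $|j|\gg0$. Thus all these pairs $(w_i,\sigma)$ are equivalent.

By Lemma 1.2(b), such pairs exist over very general $H$. The ample cone is connected, so all members of $\mathcal B(b,C)$ with first entry $w_1$ or $w_2$ are equivalent. Finally, by Lemma 4.1(a), the intermediate terms in any chain of neighbours can be modified to have rank greater than $4n^2$. This completes the step.

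Call the resulting equivalence class $[b,C]$. We have also seen that it contains $(u_j,\sigma)$ for $\sigma\in C_{\mathcal N}$ and $|j|\gg0$.

*Step 2: comparing two cusps.* Let $(b^*,C^*)$ be a cusp. Suppose that a primitive isotropic class $b\ne b^*$ is aligned with $b^*$ at some $\sigma_0\in C^*$. Take classes $u_j$ as in Step 1 for $(b^*,C^*)$, with $H_0$ the polarization of $\sigma_0$. Let $\mathcal H_j$ be the hypersurface, in a fixed small neighbourhood of $\sigma_0$, on which $u_j$ is aligned with $b$.

For $|j|\gg0$ the hypersurface $\mathcal H_j$ is non-empty. Also $\langle u_j,b\rangle>4n^2$, since $\langle b^*,b\rangle>0$. If $\sigma\in\mathcal H_j$ lies in a $b$-chamber $C$, as a very general point does, then $(u_j,\sigma)\in\mathcal B(b,C)$. Hence $[b,C]=[b^*,C^*]$.

*Step 3: the class $[b,C]$ is independent of $C$.* It is enough to cross a wall $\mathcal W$ for $b$ inside a small ball that meets no other wall. Along $\mathcal W$, some root $s$ is aligned with $b$. We claim that there are a point $\sigma_0\in\mathcal W$ in this ball and a primitive isotropic class $b'$ aligned with $b$ at $\sigma_0$, such that no root in $\omega(\sigma_0,b)^\perp$ is orthogonal to $b'$.

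If $\langle s,b\rangle\ne0$, take $\sigma_0$ very general and $b'=b$.

If $\langle s,b\rangle=0$, then $\rho\ge2$. Choose an odd prime $p\nmid\operatorname{disc}N$ such that $b^\perp/b$ is isotropic mod $p$. It is then spanned by isotropic vectors mod $p$. By weak approximation on the null quadric, there is a primitive isotropic $b'$ with
$$p\mid\langle b',b\rangle,\qquad p\nmid\langle b',s\rangle,$$
whose ray is as close as we like to any given real null ray. Take that ray to be aligned with $b$ at the centre of the ball, and outside the span of $b$ and $s$.

Let $\sigma_0$ be a very general point of $\mathcal W$ in the ball at which $b'$ is aligned with $b$. The classes $b,s,b'$ are independent mod $p$, so they form a $p$-adic basis of $\omega(\sigma_0,b)^\perp\cap N$. If a class in this lattice is orthogonal to $b'$, its $s$-coefficient is divisible by $p$. Then its square is divisible by $p$, so it is not a root. This proves the claim.

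Among all classes $b'$ as in the claim, for this $\sigma_0$, choose one $b^*$ with $|Z(b^*)|$ minimal. This is possible because only finitely many isotropic classes have $|Z|$ below a given bound. Then $\sigma_0$ is $b^*$-generic. Otherwise Lemma 1.1(a) gives an aligned root $a$ with $\langle a,b^*\rangle<0$, and the reflection $b^*+\langle a,b^*\rangle a$ contradicts minimality. In particular $b^*\ne b$.

Now apply Step 2. If $b^*\notin\mathbb Qb+\mathbb Qs$, the locus where $b^*$ is aligned with $b$ crosses $\mathcal W$ transversely, so $\mathcal H_j$ meets both sides of $\mathcal W$. Otherwise that locus is $\mathcal W$ itself. By Lemma 4.2(b), $\mathcal H_j$ then lies on one side for $j\gg0$ and on the other side for $j\ll0$. In either case the two chambers give the same class, which we now call $[b]$.

*Step 4: the class $[b]$ is independent of $b$.* If $\langle b,b^*\rangle>0$, then $b$ has positive rank on $S_{b^*}$. So it is aligned with $b^*$ at a suitable $\sigma_{B,H}$ with $H$ large, and $[b]=[b^*]$ by Step 2.

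All rational null rays near a given real null ray pair positively with a common $b^*$. Hence $[b]$ is constant on each connected component of the punctured null cone. That cone is connected if $\rho\ge2$. If $\rho=1$ it has two components, and non-proportional vectors in opposite components pair positively. ∎

## 5. Necessity of the congruence

We first extract a closed formula for $F^t$ from the model of §3.1. Given $(r,\xi,t)$ with $\xi^2=2rt$, let $x\in\Lambda_{\mathbb Q}$ be the unique vector with
$$\langle x,v\rangle=nr,\qquad\Theta(x-rv/2)=\xi.$$
Choose $e_0\in\Lambda$ with $\langle e_0,v\rangle=1$. Then
$$\xi-r\Theta(e_0)=\theta(x-rv/2-re_0). \tag{5.1}$$
Squaring (5.1) shows that $x^2=-2rj$ on the quadric, for a linear function $j$ of $(r,\xi,t)$.

**Lemma 5.1.** $F^t\big(\mathbf e(r,\xi,t)\big)=(-1)^n\,j^{\,n-1}(jv+nx)$.

*Proof.* The bundle $V_{0,\zeta}$ has Mukai vector $n!\,r^ne^{\mu}$. So Lemma 3.2(a) and (b) give the formula on $M_0$ for $x=ky_0$ and $j=1$, where $r$ can be any integer $\ge2$. By (1.2) it holds on $M$ for every $x$ with $j=1$ and such an $r$. Both sides are homogeneous polynomials of degree $n$, and the multiples of these points are Zariski dense in the quadric. ∎

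The integrality argument that follows is in the spirit of Beckmann's [Be].

*Proof of the first statement of Theorem B.* Let $K$ be the restriction of the kernel of $\Phi$ to $M\times\zeta$, for a point $\zeta\in M'$. Then $F^t(v(K))=v'$. By Taelman's theorem, $v(K)=c\,\mathbf e(r,\xi,t)$ for some $c\in\mathbb Q$.

Since $(jv+nx)^2=j^2v^2$, Lemma 5.1 and the equality $v'^2=v^2$ give $cj^n=\pm1$. After rescaling $(r,\xi,t)$ we may assume that $j=1$ and $c=\pm1$. Then
$$v'=\pm(v+nx),$$
and we must show that $x$ is integral. Note that a rational number $q$ with $n!\,q^n\in\mathbb Z$ is an integer, since $p^n\nmid n!$ for every prime $p$. The rank of $K$ is $\pm n!\,r^n$, so $r\in\mathbb Z$.

In the construction of $\Phi_0$, replace $\mathcal U$ by the ideal sheaf of the diagonal, which is also the kernel of an equivalence. Then (3.1) becomes a complex with Mukai vector $n!\,e^{\delta/2}$. By parallel transport, $M$ has topological K-classes with Mukai vectors $n!\,e^{\delta/2+l}$ for all $l\in H^2(M,\mathbb Z)$. Here $\delta$ is a class that pairs evenly with all of $H^2(M,\mathbb Z)$.

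By the Fujiki relation, the Euler pairing of such a class with $K$ is
$$\pm\,n!\,\Big(t-\xi\cdot(\tfrac\delta2+l)+\tfrac r2(\tfrac\delta2+l)^2\Big)^n.$$
So the expression in parentheses is an integer for every $l$. Subtracting its value at $l=0$, we find that $\xi\cdot l\in\mathbb Z$ for every $l$. By (5.1), $x$ pairs integrally with $v^\perp\subset\Lambda$. Since $\Lambda$ is unimodular, $x-\tau v\in\Lambda$ for some $\tau\in\mathbb Q$.

From $nx\in\Lambda$ we get $n\tau\in\mathbb Z$. From $\langle x,v\rangle=nr$ we get $(2n-2)\tau\in\mathbb Z$. So $2\tau\in\mathbb Z$. If $\tau$ were not an integer, then $n$ would be even and $x-v/2$ would be integral. But in that case
$$(x-v/2)^2=-2r-nr+\tfrac{n-1}2$$
is not an integer. Hence $x\in\Lambda$. Since $nx\in N$, we have $x\in N$. ∎

**Remark 5.2.** The congruence is visible in the examples of [ADM]. On a K3 surface of genus $n$ and Picard rank 1, their factorization shows that the universal functors for $(0,1,\chi)$ and $(0,1,\chi+2)$ agree up to an equivalence of the target and a line bundle on $S$. Tensoring the second vector with $\mathcal O_S(1)$ gives $(0,1,\chi+2n)$, which is congruent to the first mod $n$.
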